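\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand\labelenumi{(\roman{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\law}{\mathsf P}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\poly}{poly}

\title{Dimension Obstructions for Analytic and Gevrey Models of Ergodic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

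\begin{document}
\maketitle

\begin{abstract}
We study how the class of ergodic systems realized by volume-preserving diffeomorphisms depends on the dimension of the manifold. Classical results separate dimensions one, two and three. We show that, in the real-analytic and Gevrey categories, new isomorphism types keep appearing as the dimension grows. For every Gevrey order $s>1$ and every $d\ge4$, we construct a uniquely ergodic, zero-entropy diffeomorphism of class $G^s$ on a closed $d$-manifold which is not a factor of any $G^s$ map of a compact manifold of smaller dimension with an absolutely continuous invariant measure. Every additional dimension therefore produces new systems. We also construct, for every $d$, a real-analytic example in dimension $d+5$ with no analytic model in dimension at most $d$. The proofs compare upper and lower bounds for the metric entropy of the set of laws of orbit segments.

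\medskip
\noindent\textbf{Keywords:} realization problem, real-analytic diffeomorphisms, Gevrey classes, metric entropy, approximation by conjugation
\end{abstract}

\section{Introduction}

Deciding which measure-preserving transformations occur in smooth dynamics is one of the oldest problems of ergodic theory \cite{vN,FK04}. A \emph{model} of an ergodic system is a volume-preserving diffeomorphism of a compact manifold that is measurably isomorphic to it. Finite entropy is necessary for the existence of a smooth model \cite{Ku}, and it was recently shown not to be sufficient \cite{OAI}. A second part of the problem is what Fayad and Katok \cite{FK14} call \emph{phase space dependence}: if a system has a model on one manifold, on which other manifolds does it have one?

The most basic feature of the phase space is its dimension. Circle diffeomorphisms have zero entropy. An ergodic, volume-preserving $C^2$ surface diffeomorphism of positive entropy is isomorphic to the product of a Bernoulli shift and a finite cyclic permutation \cite{Pe}. To our knowledge, no restriction has been found that separates two dimensions larger than two. In particular, it was not excluded that every ergodic volume-preserving analytic diffeomorphism has an analytic model on a three-manifold. The difficulty is that an isomorphism is merely measurable, so it preserves neither dimension nor any modulus of continuity. We are led to ask:

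\begin{quote}
Is there a dimension beyond which diffeomorphisms of a given regularity produce no new ergodic systems? If not, does each additional dimension produce some?
\end{quote}

We answer both questions for every Gevrey order $s>1$, and the first one for real-analytic maps.

\subsection{Main Results}

\paragraph{Gevrey systems.}
For $s\ge1$ we write $G^s$ for the Gevrey class of order $s$, so that $G^1$ is the real-analytic class. A \emph{$G^s$ system of dimension $d$} is a $G^s$ self-map of a compact $d$-manifold together with an absolutely continuous invariant probability measure. We do not assume that the map is invertible or that the density is regular. Precise definitions are given in Section~\ref{sec:classes}.

\paragraph{Metric entropy of orbit laws.}
Entropy counts the orbit segments of one system. We count instead how many different \emph{laws} of orbit segments a class of systems can produce. At a fixed accuracy, the laws of segments of length $n$ of $G^s$ systems of dimension $d$ are captured by countably many lists, each of size $\exp(O(n^{sd+1}))$. This remains true after passing to measurable factors. Conversely, for $s>1$, small perturbations of a conjugate of a rotation produce $\exp(cn^{sd})$ well-separated laws in dimension $d$. In the analytic case we obtain $\exp(cn^{d-3})$ of them. See Section~\ref{sec:entropy}.

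\paragraph{Obstructions in every dimension.}
A Baire category argument turns these two bounds into our main result. For $d\ge4$, let $M_d$ be the product of $\T^{d-3}$ with the three-dimensional mapping torus defined in Section~\ref{sec:skew}.

\begin{theorem}[Dimension obstructions]\label{thm:main}
\leavevmode
\begin{enumerate}
\item Let $s>1$ and $d\ge4$. There is a volume-preserving $G^s$ diffeomorphism of $M_d$ that is not a factor of any $G^{s'}$ system of dimension $d'$ with
\[ s'd'<sd-1. \]
In particular, it is not a factor of any $G^s$ system of dimension less than $d$.
\item Let $d\ge6$. There is a volume-preserving real-analytic diffeomorphism of $M_d$ that is not a factor of any $G^{s'}$ system of dimension $d'$ with
\[ s'd'<d-4. \]
In particular, it is not a factor of any real-analytic system of dimension at most $d-5$.
\end{enumerate}
In both cases the diffeomorphism is uniquely ergodic and has zero entropy.
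\end{theorem}

The examples are generic in a space of skew products. Consequences for the hierarchy of realizable systems are collected in Section~\ref{sec:application}.

\subsection{Related Literature}

\paragraph{Obstructions to Realization}
If singular invariant measures are allowed, hyperbolic automorphisms of $\T^2$ already represent all ergodic systems of finite entropy \cite{LT}. Absolute continuity is therefore essential in Theorem~\ref{thm:main}. Katok and Thouvenot \cite{KT} used slow entropy to construct $\Z^2$ actions with no smooth model. The closest result for a single transformation is the zero-entropy system of \cite{OAI}, which has no smooth positive-volume model in any dimension and is obtained from an orbit-switching property of smooth maps. That result separates abstract systems from smooth ones. It does not distinguish one dimension from another, whereas our examples are themselves analytic or Gevrey diffeomorphisms. We do not use its methods.

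\paragraph{Approximation by Conjugation}
Our examples are limits of conjugates of rotations, as introduced by Anosov and Katok \cite{AK}, and we use the Baire category form of the method developed by Fathi and Herman \cite{FH}. For analytic versions based on entire conjugacies, see \cite{FK14,BK}. The orbit growth of such diffeomorphisms is studied in \cite{BKW}. Skew products in which the base drives a hyperbolic flow in both time directions appear in \cite{Ru}.

\paragraph{Metric Entropy Arguments}
The idea of proving non-representability by comparing the sizes of function classes goes back to the work of Vitushkin \cite{Vi} and Kolmogorov on superpositions; see \cite{KoT}, which also contains the entropy estimates for analytic functions. Mandache \cite{Ma} used a comparison of packing and covering numbers to prove instability in inverse problems. The distance we use between orbit laws is a version of Ornstein's $\bar d$ distance \cite{Or}.

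\subsection{Notation}

We write $\T=\R/\Z$ and $|S|$ for the cardinality of a set $S$. The letter $\nu$ denotes a multi-index, and $C$ denotes a constant that may change from line to line. The time-one map of a vector field $V$ is $\exp(V)$. In the lower bound, $\ell$ is a large integer. There, $\poly(\ell)$ is a quantity bounded by $C\ell^C$, and $a\asymp b$ means $C^{-1}b\le a\le Cb$, with $C$ independent of $\ell$, of the point considered and of the random parameter.

\section{Gevrey Systems and a Class of Skew Products}\label{sec:classes}

\subsection{Gevrey Systems and Orbit Laws}

Let $s\ge1$. A smooth map $g$ on a closed cube is of class $G^s$ if, for some $k\in\N$, all its components satisfy
\begin{equation}\label{eq:gevrey}
|\partial^\nu g|\le k^{|\nu|+1}(\nu!)^s\qquad\text{for all }\nu .
\end{equation}
This class is closed under composition, so $G^s$ manifolds and $G^s$ maps between them are defined in charts.

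\begin{definition}[Gevrey systems]
A $G^s$ system of dimension $d\ge1$ is a triple $(X,f,\mu)$. Here $X$ is a compact $d$-dimensional $G^s$ manifold, possibly with boundary, $f:X\to X$ is a $G^s$ map, and $\mu$ is an $f$-invariant probability measure that is absolutely continuous in charts. A volume-preserving map $T$ of a manifold $M$ is a factor of this system if there is a measurable $\pi:X\to M$ with $\pi_*\mu=\vol$ and $\pi\circ f=T\circ\pi$ almost everywhere.
\end{definition}

Let $M$ be a closed manifold with a normalized volume and a metric $\dist\le1$. On $M^n$ we use the metric
\[ \dist_n(o,o')=\frac1n\sum_{j=0}^{n-1}\dist(o_j,o_j'). \]
For probability measures on $M^n$, let $W_n$ be the infimum of $\E\dist_n(o,o')$ over all couplings. The \emph{orbit law} $\law_n(T)$ is the law of $(p,Tp,\dots,T^{n-1}p)$ for $p\sim\vol$. For fixed $n$, it depends continuously on a volume-preserving homeomorphism $T$ in the uniform topology.

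\subsection{Definition of $\mathcal A^s$}\label{sec:skew}

Let $A=\left(\begin{smallmatrix}2&-1\\-1&1\end{smallmatrix}\right)$ and $\lambda=(3+\sqrt5)/2$. Fix eigenvectors with $Av=\lambda v$ and $Av'=\lambda^{-1}v'$, where $v'=(1,(1+\sqrt5)/2)$. Both have irrational slope. On the mapping torus
\[ N=(\T^2\times\R)\big/\big((z,h+1)\sim(Az,h)\big) \]
we have three real-analytic flows preserving $dz\,dh$,
\[ g_t(z,h)=(z,h+t),\qquad u_c(z,h)=(z+c\lambda^{-h}v,h),\qquad u'_c(z,h)=(z+c\lambda^{h}v',h). \]
They satisfy
\begin{equation}\label{eq:comm}
g_tu_c=u_{\lambda^tc}\,g_t,\qquad g_tu'_c=u'_{\lambda^{-t}c}\,g_t .
\end{equation}
We declare their generators orthonormal. Then $g_t$ is $\lambda^{|t|}$-Lipschitz.

Fix $d\ge4$ and put $m=d-3$ and $M=M_d=\T^m\times N$. We give $M$ the volume $dx\,dz\,dh$ and the product Riemannian distance, truncated at $1$. Points are written $p=(x,y)=(x,z,h)$. The two-tori on which $x$ and $h$ are constant are called \emph{levels}. For $\alpha\in\T^m$, set $R_\alpha(x,y)=(x+\alpha,y)$.

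\paragraph{The analytic group.}
Let $\mathcal G^1$ consist of the maps
\begin{equation}\label{eq:G1}
(x,y)\mapsto(x+\alpha,\ g_{\tau(x)}u_{c(x)}y),
\end{equation}
where $\alpha\in\T^m$ and $\tau,c$ are $\Z^m$-periodic entire functions that are real on $\R^m$. Its topology is given by convergence of $\alpha$ and locally uniform convergence of $\tau,c$ on $\mathbb C^m$. By \eqref{eq:comm}, it is a topological group.

\paragraph{The Gevrey groups.}
For $s>1$ we use the Beurling class $G^{(s)}\subset G^s$. It consists of the functions for which
\[ \|f\|_R=\sum_\nu\frac{R^{|\nu|}}{(\nu!)^s}\sup|\partial^\nu f| \]
is finite for every $R>0$. On $M$ we take derivatives in the coordinates $(x,z,h)$ with $h\in[0,1]$, componentwise for vector fields. These norms are submultiplicative, and $G^{(s)}$ contains cutoff functions.

We use the following theorem of Kriegl, Michor and Rainer \cite[Section~9]{KMR}. The $G^{(s)}$ diffeomorphisms of a closed analytic manifold form a regular Lie group, modelled on the Fr\'echet space of $G^{(s)}$ vector fields. In particular, composition, inversion and $V\mapsto\exp(V)$ are continuous. Let $\mathcal G^s$ be the closed subgroup of volume-preserving $G^{(s)}$ diffeomorphisms of $M$ that cover a map of $\T^m\times\T$ of the form $(x,h)\mapsto(x+\alpha,h+\tau(x))$.

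\medskip
For all $s\ge1$, the elements of $\mathcal G^s$ are $G^s$ diffeomorphisms. They map levels to levels and preserve the area $dz$ on them.

\begin{definition}[Closure of the conjugates of rotations]
For $s\ge1$, let $\mathcal A^s$ be the closure in $\mathcal G^s$ of $\{HR_\alpha H^{-1}:H\in\mathcal G^s,\ \alpha\in\T^m\}$.
\end{definition}

The space $\mathcal A^s$ is locally completely metrizable, hence a Baire space. The maps $HR_\alpha H^{-1}$ with $\alpha$ rational are dense in it. The next statement follows the pattern of \cite{AK,FH} and is proved in Appendix~\ref{app:ergodic}.

\begin{proposition}\label{prop:ergodic}
A residual subset of $\mathcal A^s$ consists of uniquely ergodic maps of zero entropy.
\end{proposition}

\section{Metric Entropy Upper and Lower Bounds}\label{sec:entropy}

\subsection{Metric Entropy Upper Bounds}

To follow an orbit for $n$ steps, it is enough to know the map to an accuracy that is exponentially small in $n$. A Gevrey map is determined to this accuracy by polynomially many bits. The factor map and the density have no regularity, but they are needed only to a fixed accuracy.

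For a closed cube $\Delta\subset[0,1]^d$, let $\mathcal B(\Delta,k)$ be the set of maps $\Delta\to[0,1]^d$ satisfying \eqref{eq:gevrey}. We use the maximum norm on $\R^d$. The following estimate is classical in spirit \cite{KoT}, and we include its proof in Appendix~\ref{app:cover}.

\begin{lemma}\label{lem:cover}
For every $\ell\in\N$, the set $\mathcal B(\Delta,k)$ has a subset of cardinality at most $\exp(C\ell^{sd+1})$ that is $2^{-\ell}$-dense in the supremum norm. The constant $C$ depends only on $s,d,k$.
\end{lemma}

In the next proposition, $d$ is unrelated to the dimension of $M$.

\begin{proposition}[Upper bound for orbit laws]\label{prop:upper}
Let $s\ge1$ and $d\ge1$. There is a countable set $\mathfrak A$, and there are finite sets $\mathcal P_n^\fa$ of probability measures on $M^n$ for $\fa\in\mathfrak A$ and $n\in\N$, with the following properties.
\begin{enumerate}
\item We have $\log|\mathcal P_n^\fa|\le C_\fa\, n^{sd+1}$.
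\item If $T$ is a factor of a $G^s$ system of dimension $d$ and $\delta>0$, then there is $\fa\in\mathfrak A$ such that $W_n(\law_n(T),\mathcal P_n^\fa)\le4\delta$ for all $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first define the lists and then show that they approximate every factor.

\paragraph{The lists.}
An element $\fa$ specifies integers $n_0,k\ge1$ and a partition of $D=\{1,\dots,n_0\}\times[0,1]^d$ into dyadic cubes of equal size. For each cube $\Delta$ it also specifies an index $i(\Delta)\le n_0$, a point $\pi_\Delta$ in a fixed countable dense subset of $M$, and a rational weight $\mu_\Delta\ge0$. The weights sum to $1$. There are countably many such $\fa$.

Let $\widetilde\pi=\pi_\Delta$ on $\Delta$. Let $\widetilde\mu$ be the measure that is uniform on each $\Delta$ with mass $\mu_\Delta$. Fix a $2^{-kn}$-dense subset of each $\mathcal B(\overline\Delta,k)$ as in Lemma~\ref{lem:cover}. Every choice of maps $g_\Delta$ from these subsets defines $\widetilde f:D\to D$ by $\widetilde f(\xi)=(i(\Delta),g_\Delta(\xi))$ for $\xi\in\Delta$. We let $\mathcal P_n^\fa$ be the set of laws of $(\widetilde\pi\widetilde f^j\xi)_{0\le j<n}$, with $\xi\sim\widetilde\mu$, that arise in this way. Then (i) follows from Lemma~\ref{lem:cover}.

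\paragraph{Choice of $\fa$.}
Let $\pi$ be a factor map from $(X,f,\mu)$ to $T$. Choose $G^s$ coordinate cubes $\varphi_i:[0,1]^d\to X$, $i\le n_0$, whose images have interiors covering $X$. Together they form a map $\varphi:D\to X$. Fix a Riemannian metric on $X$ and a common Lipschitz constant $\Lambda\ge2$ for $f$ and the $\varphi_i$.

By Lusin's theorem, $\pi$ is continuous on a compact set $E$ with $\mu(E)>1-\delta$. Choose $\rho\in(0,1)$ such that points of $E$ at distance at most $3\rho$ have $\pi$-images at distance at most $\delta$. By absolute continuity, $\mu=\varphi_*\mu'$ for an absolutely continuous probability measure $\mu'$ on $D$.

Take the cubes so small that each $\varphi(\overline\Delta)$ has diameter at most $\rho$ and is mapped by $f$ into the image of some $\varphi_{i(\Delta)}$. We may also choose the cubes and weights so that $\widetilde\mu$ is within $\delta$ of $\mu'$ in total variation. If some $\zeta_\Delta\in E$ lies within $\rho$ of $\varphi(\Delta)$, take $\pi_\Delta$ within $\delta$ of $\pi(\zeta_\Delta)$. Otherwise take it arbitrarily. Finally, choose $k$ so large that $\Lambda2^{-k}\le\rho$ and that each $\varphi_{i(\Delta)}^{-1}f\varphi|_{\overline\Delta}$ belongs to $\mathcal B(\overline\Delta,k)$.

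\paragraph{Comparison of orbits.}
Given $n$, choose $g_\Delta$ within $2^{-kn}$ of $\varphi_{i(\Delta)}^{-1}f\varphi$. Then $\varphi\widetilde f\xi$ and $f\varphi\xi$ are at distance at most $\Lambda2^{-kn}$ for all $\xi\in D$. By induction, for $j<n$ the points $\varphi\widetilde f^j\xi$ and $f^j\varphi\xi$ are at distance at most
\[ \Lambda2^{-kn}(1+\Lambda+\dots+\Lambda^{j-1})\le(\Lambda2^{-k})^n\le\rho . \]
Suppose that $f^j\varphi\xi\in E$ and $\widetilde f^j\xi\in\Delta$. Then $\zeta_\Delta$ exists and lies within $3\rho$ of $f^j\varphi\xi$, so $\dist(\widetilde\pi\widetilde f^j\xi,\pi f^j\varphi\xi)\le2\delta$.

For $\xi\sim\mu'$, each $f^j\varphi\xi$ has law $\mu$, and $(\pi f^j\varphi\xi)_{j<n}$ has law $\law_n(T)$. The expected $\dist_n$-distance between the two sequences is thus at most $3\delta$. Replacing $\mu'$ by $\widetilde\mu$ costs at most $\delta$.
\end{proof}

\subsection{Metric Entropy Lower Bounds}

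We return to $M=M_d$ and set
\begin{equation}\label{eq:beta}
\beta=\begin{cases}sd&\text{if }s>1,\ d\ge4,\\ d-3&\text{if }s=1,\ d\ge5.\end{cases}
\end{equation}

\begin{proposition}[Lower bound for orbit laws]\label{prop:lower}
There is $\delta_0>0$ with the following property. For every nonempty open $U\subset\mathcal A^s$ there are $c>0$ and infinitely many $n$ such that $U$ contains at least $\exp(cn^\beta)$ maps whose laws $\law_n$ are at pairwise $W_n$-distance greater than $2\delta_0$.
\end{proposition}

It is essential that $\delta_0$ does not depend on $U$. We will move each point by about $\lambda^{-\ell}$ along the flow $u$, by an amount prescribed by a random trigonometric polynomial. The flow $g$ then amplifies this displacement, so that a number of its digits proportional to $\ell$ becomes visible in the orbit. Afterwards the motion is undone. We repeat this $J$ times with independent polynomials. For large $J$, an orbit displays more random digits than a change of the initial point can account for.

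The first lemma shows that the digits remain visible through an arbitrary conjugacy. Fix $r\in(0,1/4)$ so small that every ball of radius $4r$ in $M$ meets every level in a set of area at most $1/32$.

\begin{lemma}[Few close approaches]\label{lem:hits}
For every $H\in\mathcal G^s$ there is $L\in\N$ such that the following holds. Let $y\in N$, let $x_j\in\T^m$ and $o_j\in M$ for $1\le j\le k$, and let $t_0,\dots,t_k\in\R$ satisfy $t_j-t_{j-1}\ge L$. Say that $c\in\R$ \emph{hits} at $j$ if
\[ \dist\big(H(x_j,g_{t_j}u_cy),o_j\big)\le2r . \]
If $c$ is Gaussian with standard deviation at least $\lambda^{-t_0}$, then it hits at $k/2$ or more indices with probability at most $2^{1-k}$.
\end{lemma}

\begin{proof}
Let $\phi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,3r]$ and to $0$ on $[4r,\infty)$. The functions $y'\mapsto\phi(\dist(H(x,y'),o))$, indexed by $x$ and $o$, are equicontinuous. Their mean over each level is at most $1/32$, since $H$ preserves levels and their area. On each level, $u$ is a linear flow in the fixed irrational direction $v$, with speed bounded above and below. By uniform equidistribution, there is $D_0$ such that on every $u$-orbit segment of length at least $D_0$, the proportion of points $y'$ with $\dist(H(x,y'),o)\le3r$ is at most $1/16$.

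Choose $\rho\in(0,1]$ such that $\dist(H(x,u_cy'),H(x,y'))\le r$ whenever $|c|\le\rho$. Choose $L\ge1$ with $\rho\lambda^L\ge2D_0$. Let $\mathcal D_j$ be the partition of $\R$ into dyadic intervals with length in $(\rho\lambda^{-t_j}/2,\rho\lambda^{-t_j}]$. These partitions are nested. Call an interval of $\mathcal D_j$ \emph{marked} if it contains a number that hits at $j$.

By \eqref{eq:comm}, $g_{t_j}u_cy=u_{\lambda^{t_j}c}\,g_{t_j}y$. Hence $\dist(H(x_j,g_{t_j}u_cy),o_j)\le3r$ for every $c$ in a marked interval of $\mathcal D_j$. Also, each interval of $\mathcal D_{j-1}$ parametrizes a $u$-orbit segment of length at least $D_0$. So the marked intervals of $\mathcal D_j$ fill at most $1/16$ of it.

It follows that, for $S\subset\{1,\dots,k\}$, the numbers hitting at all $j\in S$ fill at most a proportion $16^{-|S|}$ of each interval of $\mathcal D_0$. Those with at least $k/2$ hits fill at most a proportion $2^k16^{-k/2}=2^{-k}$. Finally, the upper Riemann sum of the Gaussian density over $\mathcal D_0$ is at most $1+2/\sqrt{2\pi}<2$.
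\end{proof}

\paragraph{The random perturbations.}
Fix $U$. Choose $HR_\alpha H^{-1}\in U$ and $q\in\N$ with $q\alpha=0$ in $\T^m$. The construction has four parameters: an odd integer $J\ge3$, an integer $K\ge1$, a number $\eta>0$ and a large integer $\ell$. Put
\[ \eps=\frac1{K\ell},\qquad n=JK\ell,\qquad \alpha'=\alpha+\frac{\eps}{Jq}(1,0,\dots,0), \]
and introduce the functions
\[ \theta(x)=Jqx_1\in\R/J\Z,\qquad a(x)=q(x_2,\dots,x_m)\in\T^{m-1}. \]
The rotation $R_{\alpha'}$ preserves $a$ and increases $\theta$ by $\eps$. In $n$ steps, $\theta$ goes once around $\R/J\Z$.

With $h\in[0,1)$, define the $R_{\alpha'}$-invariant map $w:M\to\T^{d_0}$ by
\[ w(p)=\begin{cases}(K\ell\,\theta,\ a,\ z,\ h),& d_0=d,\quad\text{if }s>1,\\ a,& d_0=d-4,\quad\text{if }s=1.\end{cases} \]
Let $Q=\lfloor\eta\ell^s\rfloor$ and $\Gamma=\prod_{j=1}^{d_0}\{1,\dots,Q_j\}$. Here $Q_j=Q$ for all $j$, except that $Q_1=\lfloor Q/(K\ell)\rfloor$ if $s>1$. In both cases
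\begin{equation}\label{eq:Gamma}
|\Gamma|\asymp\ell^{\beta-1}.
\end{equation}
Let $\omega=(\omega_{i,k},\omega'_{i,k})$ be a family of independent standard Gaussian variables indexed by $i\in\Z/J\Z$ and $k\in\Gamma$, and set
\[ b_i(w)=|\Gamma|^{-1/2}\sum_{k\in\Gamma}\big(\omega_{i,k}\cos(2\pi k\cdot w)+\omega'_{i,k}\sin(2\pi k\cdot w)\big). \]
The covariance of $b_i(w)$ and $b_i(w')$ is $|\Gamma|^{-1}\sum_k\cos(2\pi k\cdot(w-w'))$. It vanishes when $w-w'$ is a nonzero element of the group $\Gamma^*=\prod_j(Q_j^{-1}\Z/\Z)$, which has order $|\Gamma|$. Consequently,
\begin{equation}\label{eq:indep}
\text{for each $w$, the variables $b_i(w+w^*)$, $i\in\Z/J\Z$, $w^*\in\Gamma^*$, are i.i.d.\ standard Gaussians.}
\end{equation}
We call $\omega$ \emph{admissible} if all its entries have absolute value at most $\ell$. For large $\ell$ this has probability at least $1/2$.

Finally, let $\psi=\ell\psi_0$, where $\psi_0:\T\to[0,2]$ is defined as follows. If $s=1$, then $\psi_0(\theta)=1-\cos2\pi\theta$. If $s>1$, then $\psi_0$ is a $G^{(s)}$ function that equals $1-\cos2\pi\theta$ on $[1/4,3/4]$ and vanishes on $[-1/8,1/8]$. On the interval $I=[0.27,0.42]$ we have
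\begin{equation}\label{eq:psi}
1.12\,\ell\le\psi\le1.88\,\ell,\qquad \psi'\ge3\ell .
\end{equation}

The next lemma produces the required diffeomorphisms. It is the only step in which the analytic and Gevrey cases are treated separately, and its proof is given in Appendix~\ref{app:perturb}.

\begin{lemma}[Writing and amplifying a displacement]\label{lem:perturb}
For every odd $J\ge3$ there are $K$ and $\eta$, a measurable set $M_0\subset M$ with $\vol(M_0)\ge0.9$, and a measurable function $\kappa:M_0\to[1,\lambda]$, such that the following holds for all large $\ell$. For every admissible $\omega$ there is a map $\Phi_\omega\in\mathcal G^s$ of the form $\Phi_\omega(x,y)=(x,F_\omega(x,y))$ with these properties.
\begin{enumerate}
\item The map $T_\omega=(H\Phi_\omega)R_{\alpha'}(H\Phi_\omega)^{-1}$ belongs to $U$.
\item The map $\Phi_\omega$ is $\lambda^{3\ell}$-Lipschitz.
\item Let $p=(x,y)\in M_0$ and $c_i(p)=\lambda^{-\ell}\kappa(p)b_i(w(p))$. If $x'=x+j\alpha'$ and $\theta(x')\in i+I$, then
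\[ \dist\big(F_\omega(x',y),\ g_{\psi(\theta(x'))}u_{c_i(p)}y\big)\le\lambda^{-\ell/10}. \]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Set $\delta_0=r/200$. Given $U$, choose $H,\alpha,q$ as above and take $L$ from Lemma~\ref{lem:hits}. Put $J=300dL+1$ and apply Lemma~\ref{lem:perturb}. All estimates below are for large $\ell$. Since $H\Phi_\omega$ preserves volume, $\law_n(T_\omega)$ is the law of
\[ Y_\omega(p)=\big(H\Phi_\omega R_{\alpha'}^jp\big)_{0\le j<n},\qquad p\sim\vol. \]
Fix an admissible $\bar\omega$. Call an admissible $\omega$ \emph{close} if $W_n(\law_n(T_\omega),\law_n(T_{\bar\omega}))\le2\delta_0$. We show that close parameters are very rare.

By Lemma~\ref{lem:perturb}(ii), the map $Y_{\bar\omega}$ is $C\lambda^{3\ell}$-Lipschitz for $\dist_n$. Its image therefore has a $\delta_0$-dense subset $\mathcal N$ with $|\mathcal N|\le\lambda^{4d\ell}$.

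\paragraph{An unlikely event at a single point.}
Let $p=(x,y)\in M_0$. Write $\theta_j=\theta(x+j\alpha')$ and $S_i=\{0\le j<n:\theta_j\in i+I\}$. The numbers $\theta_j$, $j\in S_i$, form an arithmetic progression with step $\eps$, and $|S_i|\ge0.14K\ell$. For $o\in\mathcal N$, let $\mathcal C_i(p,o)$ be the set of $c\in\R$ such that
\[ \dist\big(H(x+j\alpha',g_{\psi(\theta_j)}u_cy),o_j\big)\le2r \]
for at least half of the $j\in S_i$. This set does not depend on $\omega$.

Split the progression into $LK$ subprogressions with step $LK\eps=L/\ell$. Each has at least $\ell/(10L)$ terms. By \eqref{eq:psi}, the values of $\psi$ along each of them exceed $\ell+L$ and increase in steps of at least $L$. An element of $\mathcal C_i(p,o)$ hits at half or more of the terms of some subprogression. Lemma~\ref{lem:hits} with $t_0=\ell$ gives
\[ \P\big(c_i(p)\in\mathcal C_i(p,o)\big)\le2LK\,2^{-\ell/(10L)}\le2^{-\ell/(20L)}. \]
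Let $\mathcal E(p)$ be the event that, for some $o\in\mathcal N$, we have $c_i(p)\in\mathcal C_i(p,o)$ for at least $J/2$ indices $i$. The $c_i(p)$ are independent, so our choice of $J$ yields
\begin{equation}\label{eq:single}
\P(\mathcal E(p))\le\lambda^{4d\ell}\,2^J\,2^{-J\ell/(40L)}\le e^{-\ell}.
\end{equation}
For $p\notin M_0$, let $\mathcal E(p)$ be empty. Define $\mathcal V(\omega)=\vol\{p:\omega\in\mathcal E(p)\}$.

\paragraph{Close parameters satisfy $\mathcal V\ge0.4$.}
Let $\omega$ be close. By Markov's inequality, $Y_\omega(p)$ is within $4\delta_0$ of the image of $Y_{\bar\omega}$ for a set of $p$ of volume at least $1/2$. Hence, for a set of $p\in M_0$ of volume at least $0.4$, there is $o\in\mathcal N$ with $\dist_n(Y_\omega(p),o)\le5\delta_0=r/40$.

For such $p$ and $o$, at most $n/40$ indices $j$ satisfy $\dist(Y_\omega(p)_j,o_j)>r$. The number of $i$ for which more than half of $S_i$ consists of such indices is at most $(n/40)/(0.07K\ell)<J/2$. For every other $i$, Lemma~\ref{lem:perturb}(iii) and the uniform continuity of $H$ give $c_i(p)\in\mathcal C_i(p,o)$. Thus $\omega\in\mathcal E(p)$, and $\mathcal V(\omega)\ge0.4$.

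\paragraph{Many independent points.}
The coordinates $(x,z,h)$ with $h\in[0,1)$ identify $(M,\vol)$ with $\T^d$ as a measure space. Under this identification, $w$ is a surjective homomorphism. Choose a set $\Sigma\subset\T^d$ that $w$ maps bijectively onto $\Gamma^*$. The event $\mathcal E(p)$ depends only on $(b_i(w(p)))_i$. By \eqref{eq:indep}, the events $\mathcal E(p+t)$, $t\in\Sigma$, are therefore independent for each $p$. Translation invariance gives
\[ |\Gamma|\,\mathcal V=\int\sum_{t\in\Sigma}\mathbf 1_{\mathcal E(p+t)}\,dp . \]
By Jensen's inequality and \eqref{eq:single},
\[ \E\,e^{\ell|\Gamma|\mathcal V}\le\int\prod_{t\in\Sigma}\E\exp\big(\ell\,\mathbf 1_{\mathcal E(p+t)}\big)\,dp\le2^{|\Gamma|}. \]
It follows that $\P(\mathcal V\ge0.4)\le2^{|\Gamma|}e^{-0.4\ell|\Gamma|}\le e^{-\ell|\Gamma|/3}$.

\paragraph{The packing.}
We have shown that, for every admissible $\bar\omega$, the parameters close to $\bar\omega$ lie in an event of probability at most $e^{-\ell|\Gamma|/3}$. The admissible parameters have probability at least $1/2$. Selecting them one at a time, we obtain at least $\frac12e^{\ell|\Gamma|/3}$ maps $T_\omega\in U$ whose orbit laws are at pairwise distance greater than $2\delta_0$. By \eqref{eq:Gamma}, $\ell|\Gamma|\asymp n^\beta$.
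\end{proof}

\section{Obstructions to Realization}\label{sec:obstruction}

We now combine the two entropy bounds.

\begin{theorem}\label{thm:generic}
Let $s$, $d$ and $\beta$ be as in \eqref{eq:beta}. There is a residual subset of $\mathcal A^s$ none of whose elements is a factor of a $G^{s'}$ system of dimension $d'$ with $s'd'+1<\beta$.
\end{theorem}

\begin{proof}
Increasing $s'$ enlarges the class of systems, so it suffices to consider rational $s'$. There are then countably many pairs $(s',d')$, and we fix one. Let $\mathfrak A$ and $\mathcal P_n^\fa$ be given by Proposition~\ref{prop:upper} for this pair. The sets
\[ O_\fa=\{T\in\mathcal A^s:\ W_n(\law_n(T),\mathcal P_n^\fa)>\delta_0\text{ for some }n\} \]
are open.

They are also dense. Let $U$ be nonempty and open. Since $s'd'+1<\beta$, for some $n$ Proposition~\ref{prop:lower} provides more than $|\mathcal P_n^\fa|$ maps in $U$ whose orbit laws are at pairwise distance greater than $2\delta_0$. Each element of $\mathcal P_n^\fa$ is within $\delta_0$ of at most one of these laws. So one of the maps lies in $O_\fa$.

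The intersection $\bigcap_{\fa}O_\fa$ is thus residual. By Proposition~\ref{prop:upper}(ii) with $\delta=\delta_0/4$, it contains no factor of a $G^{s'}$ system of dimension $d'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a map in the intersection of the residual sets from Theorem~\ref{thm:generic} and Proposition~\ref{prop:ergodic}. The condition $s'd'+1<\beta$ reads $s'd'<sd-1$ for $s>1$, and $s'd'<d-4$ for $s=1$. For the last sentence of part (i), note that $s(d-1)<sd-1$ because $s>1$.
\end{proof}

\section{Application to the Realization Hierarchy}\label{sec:application}

Let $\mathcal R(s,d)$ be the class of ergodic systems that are isomorphic to a volume-preserving $G^s$ diffeomorphism of a closed manifold of dimension at most $d$. These classes increase with $s$ and with $d$.

\begin{corollary}\label{cor:hierarchy}
\leavevmode
\begin{enumerate}
\item For every $s>1$, all the inclusions $\mathcal R(s,1)\subset\mathcal R(s,2)\subset\mathcal R(s,3)\subset\cdots$ are strict.
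\item For every $d\ge1$, we have $\mathcal R(1,d)\subsetneq\mathcal R(1,d+5)$.
\item For $d\ge4$ and $1\le s'<s-1/d$, we have $\mathcal R(s',d)\subsetneq\mathcal R(s,d)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first two inclusions in (i) are strict by the classical results recalled in the introduction. Indeed, the automorphism $A$ of $\T^2$ has positive entropy. Its product with an irrational rotation has positive entropy and infinitely many eigenvalues, so it has no model on a surface \cite{Pe}. All other statements follow from Theorem~\ref{thm:main}.
\end{proof}

Theorem~\ref{thm:main} excludes factors, so its obstruction passes to every extension of the examples. For instance, the product of one of them with $A$ is an ergodic diffeomorphism of positive entropy in dimension $d+2$, subject to the same restrictions on $s'd'$.

\section{Conclusion and Further Directions}

We have shown that no finite dimension exhausts the analytic realization problem, and that in each Gevrey class of order $s>1$ every dimension contains new ergodic systems. The obstruction is the number of bits needed to describe the law of an orbit segment, which is governed by the product of the Gevrey order and the dimension.

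Our results leave three points open. First, we do not prove that $\mathcal R(1,d)\ne\mathcal R(1,d+1)$ for every $d$. Without cutoff functions, our perturbations carry information in only $d-4$ of the variables. Second, for $s>1$ the exponents $sd$ and $sd+1$ in our lower and upper bounds differ by one. Closing this gap from below would remove the loss $1/d$ in Corollary~\ref{cor:hierarchy}(iii). Third, Theorem~\ref{thm:main} does not exclude $C^\infty$ models, because Lemma~\ref{lem:cover} has no polynomial analogue in that class.

\appendix

\section{Proofs from Section~\ref{sec:classes}}

\subsection{Proof of Proposition~\ref{prop:ergodic}}\label{app:ergodic}

\paragraph{Zero entropy.}
For $k\in\N$, the set of $T$ with $\sup_p\dist(T^np,p)<1/k$ for some $n\ge k$ is open. It is dense because it contains all periodic maps in $\mathcal A^s$. A map in all of these sets is rigid, and hence has zero entropy.

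\paragraph{Unique ergodicity.}
For $f\in C(M)$ and $\delta>0$, let $O(f,\delta)$ be the open set of $T\in\mathcal A^s$ such that
\[ \Big\|\frac1n\sum_{j<n}f\circ T^j-\int f\,d\vol\Big\|_\infty<\delta\qquad\text{for some }n. \]
If $T\in O(f,\delta)$, every $T$-invariant probability measure integrates $f$ to within $\delta$ of $\int f\,d\vol$. Since $C(M)$ is separable, it suffices to show that each $O(f,\delta)$ is dense.

Let $T=HR_\alpha H^{-1}$ with $q\alpha=0$. Put $S(x)=\sin(2\pi qx_1)$ and
\[ \Phi(x,y)=(x,\ g_{tS(x)}u_{cS(x)}y),\qquad t,c>0. \]
Then $\Phi\in\mathcal G^s$ commutes with $R_\alpha$. So $T'=(H\Phi)R_{\alpha'}(H\Phi)^{-1}$ tends to $T$ as $\alpha'\to\alpha$. Take $\alpha'$ generating a dense subgroup of $\T^m$. Then the Birkhoff averages of $f$ under $T'$ converge uniformly. With $f_1=f\circ H$, their limit at the point $H\Phi(x',z,h)$, $h\in[0,1]$, is
\begin{equation}\label{eq:limit}
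\int_{\T^m}f_1\big(x,\ z+cS(x)\lambda^{-h}v,\ h+tS(x)\big)\,dx .
\end{equation}
By the Riemann--Lebesgue lemma, $\int\phi(x)e^{i\xi S(x)}dx\to0$ as $|\xi|\to\infty$, uniformly for $\phi$ in a compact subset of $C(\T^m)$. Fix $t$, approximate $f_1$ by trigonometric polynomials in $z$, and recall that $v$ has irrational slope. As $c\to\infty$, the expression \eqref{eq:limit} converges uniformly in $(z,h)$ to
\[ \int_{\T^m}f_2(x,h+tS(x))\,dx, \]
where $f_2\in C(\T^m\times\T)$ is the mean of $f_1$ over levels. By the same argument in the variable $h$, this converges uniformly to $\int f_2=\int f\,d\vol$ as $t\to\infty$. Choosing $t$, then $c$, and then $\alpha'$, we obtain $T'\in O(f,\delta)$ arbitrarily close to $T$. \qed

\section{Proofs from Section~\ref{sec:entropy}}

\subsection{Proof of Lemma~\ref{lem:cover}}\label{app:cover}

Divide $\Delta$ into at most $C\ell^{(s-1)d}$ cubes of side $\rho\le2^{-d-4}k^{-2}\ell^{1-s}$. On each cube, expand $g\in\mathcal B(\Delta,k)$ about the centre up to degree $\ell-1$. Since $\nu!\le\ell^{|\nu|}$ for $|\nu|\le\ell$, the remainder is at most
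\[ k(\ell+1)^d(k\rho\,\ell^{s-1})^\ell\le2^{-\ell-3}. \]
Each component has at most $\ell^d$ normalized coefficients $\rho^{|\nu|}\partial^\nu g/\nu!$, and they are bounded by $k$. Round them to multiples of $2^{-\ell-3}\ell^{-d}$. Two maps with the same rounded coefficients differ by less than $2^{-\ell}$. Each coefficient takes at most $e^{C\ell}$ values, and there are at most $C\ell^{sd}$ coefficients in total. Choose one map for each collection of rounded coefficients that occurs. \qed

\subsection{Proof of Lemma~\ref{lem:perturb}}\label{app:perturb}

In both cases we show that $\Phi_\omega R_{\alpha'}\Phi_\omega^{-1}$ lies in a prescribed neighbourhood of $R_\alpha$ in $\mathcal G^s$. This gives (i), because conjugation by $H$ is continuous and $T_\omega\in\mathcal A^s$. Note that $\alpha'\to\alpha$ as $\ell\to\infty$. Also, for admissible $\omega$, the $b_i$ and their derivatives up to any fixed order are bounded by $\poly(\ell)$ on the real domain.

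\paragraph{The case $s>1$: construction.}
Choose $G^{(s)}$ cutoff functions $\chi:\R/J\Z\to[0,1]$ and $\zeta:[0,1]\to[0,1]$ as follows. The function $\chi$ is supported in $[1/32,31/32]$ and equals $1$ on $[1/16,15/16]$. The function $\zeta$ has compact support in $(0,1)$ and equals $1$ on $[0.05,0.95]$. Put $\chi_i(\theta)=\chi(\theta-i)$.

Let $\partial_v$ and $\partial_{v'}$ be the directional derivatives in the variable $z$. For $k\in\Gamma$, the two components $k_z$ corresponding to $z$ are positive, so $k_z\cdot v'\ge1$. Termwise integration therefore gives a trigonometric polynomial $\Psi_i$ with $\partial_{v'}\Psi_i=b_i$, with the same frequencies and with coefficients bounded by $\ell$. In the coordinates with $h\in[0,1)$, define
\[ Z_i(p)=\lambda^{-\ell}\zeta(h)\big(\partial_{v'}\Psi_i(w(p))\,v-\partial_v\Psi_i(w(p))\,v'\big). \]
This is a divergence-free $G^{(s)}$ vector field on $M$. It is tangent to the levels and invariant under $R_{\alpha'}$. We set
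\[ \Phi_\omega=\exp\big(\psi(\theta)\partial_h\big)\circ\exp\Big(\sum_i\chi_i(\theta)Z_i\Big)\in\mathcal G^s. \]

\paragraph{The case $s>1$: verification.}
Let $\eps<1/32$. For each $\theta$, at most one $\chi_i$ is nonzero somewhere on $[\theta,\theta+\eps]$. Moreover, on this interval either $\psi$ vanishes or all $\chi_i$ are constant. Hence $\Phi_\omega R_{\alpha'}\Phi_\omega^{-1}=R_{\alpha'}\circ\exp(V)$, where
\[ V=\big(\psi(\theta+\eps)-\psi(\theta)\big)\partial_h+\sum_i\big(\chi_i(\theta+\eps)-\chi_i(\theta)\big)Z_i . \]
Indeed, at most one term of $V$ is nonzero above any given $x$. By continuity of $\exp$, it suffices to make $\|V\|_R$ small for one prescribed $R$.

The first term of $V$ has norm at most $C\ell\eps=C/K$, with $C$ independent of $K$ and $\ell$. We choose $K$ large. Next, as a function of $(x,z,h)$, the character $e^{2\pi ik\cdot w}$ with $k\in\Gamma$ has frequency at most $JqQ$ in each variable, by the definition of $Q_1$. Since $\sum_jt^j/(j!)^s\le\exp(st^{1/s})$ for $t\ge0$, we get
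\[ \|Z_i\|_R\le\poly(\ell)\,\lambda^{-\ell}\exp(C\eta^{1/s}\ell), \]
with $C$ independent of $\eta$ and $\ell$. For small $\eta$ this tends to zero. As the norm is submultiplicative, (i) follows.

The field $\sum_i\chi_iZ_i$ has $C^1$ norm at most $\poly(\ell)\lambda^{-\ell}$, so its time-one map is $2$-Lipschitz. The map $\exp(\psi(\theta)\partial_h)$ has Lipschitz constant at most $\lambda^{2\ell}+\poly(\ell)$. This proves (ii).

For (iii), let $M_0=\{0.05\le h\le0.95\}$ and $\kappa(p)=\lambda^h$. If $\theta(x')\in i+I$, then $\chi_i(\theta(x'))=1$, and $w(x',y)=w(p)$. The flow of $Z_i$ moves $y$ by the vector $Z_i(p)$, up to an error $\poly(\ell)\lambda^{-2\ell}$. So the image of $y$ lies within $\poly(\ell)\lambda^{-2\ell}$ of $u'_{c'}u_{c_i(p)}y$, for some $c'$ with $|c'|\le\poly(\ell)\lambda^{-\ell}$. Now apply $g_\psi$. By \eqref{eq:comm} the parameter $c'$ is contracted, and by \eqref{eq:psi} the error grows by a factor of at most $\lambda^{1.88\ell}$. This proves (iii).

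\paragraph{The case $s=1$: construction.}
We replace the cutoffs by entire functions whose derivatives contain the factor $\lambda^{-\psi}$. This factor compensates for the expansion by $g_\psi$. For integers $|k|<J/2$, let
\[ \gamma_k=\int_{-1/2}^{1/2}\lambda^{-\psi(\theta)}\cos(2\pi k\theta/J)\,d\theta . \]
The integrand is positive, and it is $1-o(1)$ on $[-1/\ell,1/\ell]$. Hence $\gamma_k\ge1/\ell$ for large $\ell$. The real trigonometric polynomial
\[ \Theta(\theta)=\frac1J\sum_{|k|<J/2}\gamma_k^{-1}\cos(2\pi k\theta/J) \]
is bounded by $\ell$ on $\R$. Since $J$ is odd and $\psi$ is even and $1$-periodic, we have for $j\in\Z$
\[ \int_{j-1/2}^{j+1/2}\lambda^{-\psi}\,\Theta\,d\theta=\frac1J\sum_{|k|<J/2}\cos(2\pi kj/J)=\mathbf 1_{\{j\equiv0\bmod J\}}. \]
It follows that
\[ \chi_i(\theta)=\int_{i-1/2}^\theta\lambda^{-\psi(t)}\big(\Theta(t-i)-\Theta(t-i-1)\big)\,dt \]
is entire and $J$-periodic, and that $\chi_i(j+1/2)=\mathbf 1_{\{j\equiv i\bmod J\}}$. We define $\Phi_\omega\in\mathcal G^1$ by
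\[ F_\omega(x,y)=g_{\psi(\theta)}u_{B(\theta,a)}\,y,\qquad B(\theta,a)=\lambda^{-\ell}\sum_i\chi_i(\theta)b_i(a). \]

\paragraph{The case $s=1$: verification.}
By \eqref{eq:comm}, the map $\Phi_\omega R_{\alpha'}\Phi_\omega^{-1}$ has the form \eqref{eq:G1}, with rotation vector $\alpha'$, with $\tau=\psi(\theta+\eps)-\psi(\theta)$, and with
\begin{align*}
c&=\lambda^{\psi(\theta)}\big(B(\theta+\eps,a)-B(\theta,a)\big)\\
&=\lambda^{-\ell}\sum_ib_i(a)\int_0^\eps\lambda^{\psi(\theta)-\psi(\theta+t)}\big(\Theta(\theta+t-i)-\Theta(\theta+t-i-1)\big)\,dt .
\end{align*}
It suffices to make $\tau$ and $c$ small on one prescribed strip $|\operatorname{Im}x|\le R$. On this strip, for $0\le t\le\eps$,
\[ |\psi(\theta+t)-\psi(\theta)|\le C/K,\qquad|\Theta(\theta+t-i)|\le C\ell,\qquad|b_i(a)|\le\poly(\ell)e^{C\eta\ell}, \]
with $C$ independent of $K$, $\eta$ and $\ell$. Choose $K$ large, and choose $\eta$ with $e^{C\eta}<\lambda$. Then $\tau$ is as small as required, and $c\to0$ as $\ell\to\infty$. This proves (i).

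On the real domain, $B$ has $C^1$ norm at most $\poly(\ell)\lambda^{-\ell}$. So (ii) follows as in the first case.

For (iii), take $M_0=M$ and $\kappa=1$. If $\theta\in i+I$, then $\psi\ge1.12\ell$ on $[\theta,i+1/2]$. Therefore
\[ |\chi_j(\theta)-\mathbf 1_{\{j=i\}}|\le2\ell\lambda^{-1.12\ell}\quad\text{for all }j\in\Z/J\Z,\qquad|B(\theta,a)-c_i(p)|\le\poly(\ell)\lambda^{-2.12\ell}. \]
The map $g_\psi$ multiplies this error by at most $\lambda^{1.88\ell}$, which proves (iii). \qed

\end{document}
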